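# The Rössler system has a complete Feigenbaum cascade

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove, without computer assistance, that the Rössler system with small $a$ follows the period-doubling route to chaos as $c$ increases. Its basic limit cycle undergoes infinitely many nondegenerate period doublings, with no other bifurcations in between. The ratios of successive parameter gaps converge to Feigenbaum's constant. At the accumulation point the attractor is a solenoid. Beyond it the entropy is positive, and for a set of $c$ of positive measure there is a strange attractor with an SRB measure. These attractors attract almost every point of a large neighbourhood of the origin.

## 1. Introduction

The Rössler system [Ro] is
$$\dot x=-y-z,\qquad \dot y=x+ay,\qquad \dot z=b+z(x-c). \tag{1}$$
When $a,b$ are fixed and $c$ increases, simulations show a limit cycle that doubles its period again and again. The doublings accumulate at the rate $\delta=4.669\ldots$, and a strange attractor follows. This is the standard example of the period-doubling route to chaos in a differential equation.

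### Previous results

Wilczak and Zgliczyński [WZ] proved by computer that for $a=b=0.2$ the first two doublings occur, at $c\approx2.832$ and $c\approx3.837$, and are joined by a branch of period-two orbits. Validation methods of this kind (see also [HL]) treat finitely many bifurcations. Horseshoes and infinite families of periodic orbits have been established by computer in [Zg, GZ, WSB].

Caby [Ca] recently verified a homoclinic tangency for $a=b=0.2$ and deduced SRB measures for a set of $c$ of positive measure. As he points out, these live on small attractors near the orbit of tangency, which are not identified with the large attractor seen in simulations. Tangencies also create cascades [YA], but these start from orbits of high period near the tangency. Fowler and McGuinness [FM] derived an approximate return map for large $c$ by formal asymptotics.

Universality is known for transverse families of unimodal maps [Ly] and for suitable nearby maps in higher dimension [CEK, CLM]. To our knowledge, the primary cascade of (1) has not previously been shown to be infinite, or to obey Feigenbaum's law, for any $(a,b)$.

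### Results

Put
$$L=\log\frac{a^{-3/2}}{b},\qquad c_0=(12\pi^3a^3L)^{-1/2},$$
$$\Sigma=\{x=c,\ \dot x>0\},\qquad Z=\{x^2+y^2\le c^2/9,\ |z|\le1\}.$$

**Theorem 1.** *For every $A\ge1$ there is $a_0>0$ such that the following holds whenever $0<a<a_0$ and $a^A\le b\le A$.*

*For each $c\in[c_0,8c_0]$ there is a rectangle $Q\subset\Sigma$ that the first return map $P$ sends into its interior. Every orbit starting in $Z$ reaches $Q$, except those on the one-dimensional stable manifold of the equilibrium near the origin. There are parameters $c_0<c_1<c_2<\cdots\to c_\infty<8c_0$ with the following properties.*

1. ***Complete cascade.*** *For $c_n<c\le c_{n+1}$, the map $P|Q$ has exactly $n+1$ cycles, of periods $1,2,\dots,2^n$. Every orbit converges to one of them. The last cycle is asymptotically stable and attracts almost every point of $Z$; the others are saddles. At $c_{n+1}$ the last cycle undergoes a nondegenerate supercritical period doubling.*

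2. ***Universality.*** *The sequence $\delta^n(c_\infty-c_n)$ has a positive finite limit. In particular,*
$$\lim_{n\to\infty}\frac{c_n-c_{n-1}}{c_{n+1}-c_n}=\delta .$$

3. ***Solenoid.*** *At $c_\infty$ there is an invariant Cantor set on which $P$ is conjugate to the dyadic adding machine. Its suspension attracts almost every point of $Z$.*

4. ***Onset of chaos.*** *$P|Q$ has positive topological entropy if and only if $c>c_\infty$.*

5. ***Strange attractor.*** *For a set of $c\in(c_\infty,8c_0)$ of positive Lebesgue measure, $P|Q$ has a unique SRB measure. Almost every point of $Z$ is generic for its suspension and has a positive upper Lyapunov exponent.*

6. ***Location.*** *As $a\to0$, $c_n/c_0\to\mu_n^{3/2}$ for $1\le n\le\infty$. Here $\mu_1=2<\mu_2<\cdots\to\mu_\infty$ are the doubling parameters of the Ricker family*
$$f_\mu(s)=s+\mu-e^s .$$

The theorem covers the family $a=b$ of [WZ] for all small $a$. It also covers any fixed $b>0$, such as $b=0.2$. We do not estimate $a_0$, so we make no claim about $a=0.2$ itself.

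The first step is an exact singular limit. Write $c=c_0\mu^{3/2}$ and let $\mathcal M=\{\mu\in\mathbb C:\ \tfrac12<|\mu|<5,\ |\arg\mu|<\tfrac14\}$.

**Theorem 2.** *There are coordinates $(s,w)$ on part of $\Sigma$ with the following property. Given a ball in $\mathbb C^2$, for small $a$ the first return map extends holomorphically to $\mu\in\mathcal M$ and $(s,w)$ in that ball. As $a\to0$,*
$$P(s,w)\longrightarrow\big(s+\mu-(1+w)e^s,\ 0\big)$$
*uniformly there, and uniformly in $b\in[a^A,A]$. For real arguments, the return time is $2\pi+o(1)$ and $\det DP\asymp e^{-2\pi c}$.*

Convergence alone yields only finitely many doublings for each $a$. We therefore prove that the Ricker family crosses the stable manifold of renormalization transversally (§5), and then renormalize the two-dimensional return map (§6).

Section 5 uses Thurston's contraction principle for quadratic differentials [DH], which Tsujii, Epstein and Levin applied to transversality; see [LSS] for the history. Section 6 adapts the change of variables of [CLM] to maps that are not in Hénon form, and uses the scaling argument of [CEL].

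## 2. Proof of Theorem 2

All asymptotics refer to $a\to0$ and are uniform in $b,\mu,s,w$. The symbol $\sim$ means that the ratio tends to $1$. The letters $C,k$ denote positive constants. Note that $L\asymp\log(1/a)$ and $\log(c/4\pi b)\sim L$.

### Coordinates

With $u=x-c$ and $v=-y$, the system is
$$\dot u=v-z,\qquad \dot v=-u-c+av,\qquad \dot z=b+uz. \tag{2}$$
Let $\omega=(1-a^2/4)^{1/2}$, $S(t)=\omega^{-1}e^{at/2}\sin\omega t$ and $B(t)=\int_0^tS$. Then $S'=1-B+aS$. A solution with $u(0)=0$ and $v(0)=V$ satisfies
$$\begin{aligned}u&=u_0-n,& u_0&=VS-cB,\\ n(t)&=\int_0^t\big(1-B(t-t')\big)z(t')\,dt',& v(t)&=u_0'(t)+\int_0^tS(t-t')z(t')\,dt'.\end{aligned} \tag{3}$$

We parametrize $V$ by the next zero $\tau$ of $u_0$, and put $G=\int_0^\tau u_0$. For small complex $\tau$,
$$V=c\frac{B(\tau)}{S(\tau)}=\frac{c\tau}2(1+O(\tau)),\qquad G=\frac{c\tau^3}{12}(1+O(\tau)),\qquad \frac{dG}{dV}=B(\tau)\sim\frac{\tau^2}2. \tag{4}$$
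Define $(s,w)$ by
$$G=s+\log\frac{c}{4\pi b},\qquad z(0)=b\ell(1+2w),\qquad \ell=\pi\sqrt{a/\mu}.$$
Both $V/c$ and $(G/c)^{1/3}$ are univalent functions of $\tau$ near $0$, uniformly in $a$. So $\tau$ and $V$ are holomorphic functions of $(\mu,s)$, positive for real arguments. They satisfy
$$c\tau^3\sim12L,\qquad \pi ac\tau\sim\mu,\qquad V\sim\frac{\mu}{2\pi a},\qquad \ell\sim\sqrt{\frac\pi{2V}}\sim\tau\sqrt{\frac{\pi}{12L}}. \tag{5}$$
With $h=\sqrt a$, it follows that
$$|V|\asymp h^{-2},\qquad |\ell|\asymp h,\qquad |\tau|\asymp h\sqrt L,\qquad b|e^G|\asymp|c|\asymp\frac1{h^2|\tau|}. \tag{6}$$

We continue the solution in complex time along the segments $\Gamma_1=[0,\tau]$ and $\Gamma_2=[\tau,2\pi]$. The bounds below show that the continuation exists. It then depends holomorphically on the data.

### Step 1: the rise of $z$

On $\Gamma_1$ we have $u_0''=-c(1+O(\tau))$, so $u_0=\frac c2t(\tau-t)(1+O(\tau))$. Put $\Phi(t)=\int_0^tu_0$. Uniformly for $0<\xi\le1$,
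$$\Phi(\xi\tau)\sim L(3\xi^2-2\xi^3),\qquad G-\Phi(\tau-\xi\tau)\sim L(3\xi^2-2\xi^3).$$
Laplace's method gives
$$\int_{\Gamma_1}e^{-\Phi}\,dt\sim\ell,\qquad \int_{\Gamma_1}e^{\Phi}\,dt\sim\ell e^G .$$
The integrands are bounded in modulus by $e^{-k|t|^2/h^2}$ and $|e^G|e^{-k|t-\tau|^2/h^2}$ respectively.

With $N(t)=\int_0^tn$,
$$z(t)=e^{\Phi(t)-N(t)}\Big(z(0)+b\int_0^te^{N-\Phi}\Big).$$
As long as $|N|\le1$, this gives $|z|\le Cbh|e^\Phi|$. Then by (3) and (6),
$$|N|\le Cbh\int_{\Gamma_1}|\tau-t|\,|e^{\Phi}|\,|dt|\le Cbh^3|e^G|=O(L^{-1/2}).$$
Hence the solution exists on all of $\Gamma_1$, with $N=o(1)$. We obtain
$$z(\tau)=b\ell e^G(2+2w+o(1)),\qquad \int_{\Gamma_1}z\,dt=b\ell^2e^G(2+2w+o(1)), \tag{7}$$
and $\int_{\Gamma_1}|z|\,|dt|=O(1/|\tau|)$.

### Step 2: the decay of $z$

On bounded sets, $S=\sin t+O(a)$ and $B=1-\cos t+O(a)$. Also $V/c=\tan(\tau/2)+O(a)$. Therefore
$$u_0(t)=-\frac{2c}{\cos(\tau/2)}\sin\frac t2\,\sin\frac{t-\tau}2+O(1/|\tau|). \tag{8}$$

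Write $t=\tau+\xi(2\pi-\tau)$ with $0\le\xi\le1$. The entire function $\sin\zeta/(\zeta(\pi-\zeta))$ is positive on $[0,\pi]$. So the product of the two sines equals
$$\xi(1-\xi)\,\big[\xi\pi+(1-\xi)\tau/2\big]\,\big[(1-\xi)\pi+\xi\tau/2\big]$$
times a factor of modulus $\asymp1$ and argument $o(1)$. Each bracket has argument at most $|\arg\tau|\le\frac18+o(1)$ in absolute value. Their product has modulus at least $k|\tau|$. Moreover $|\arg c|\le\frac38$.

Let $d(t)$ be the distance from $t$ to the nearer end of $\Gamma_2$. As long as $|n|\le1/h$, we conclude that
$$\operatorname{Re}\Big(u\,\frac{dt}{|dt|}\Big)\le-\frac{k\,d(t)}{h^2}+\frac2h .$$
The integral of $d$ over a subsegment of length $l$ is at least $l^2/4$. Thus, for $t'$ preceding $t$ on $\Gamma_2$,
$$\Big|\exp\int_{t'}^tu\Big|\le Ce^{-k|t-t'|^2/h^2},\qquad |z(t)|\le C|z(\tau)|e^{-k|t-\tau|^2/h^2}+Cbh. \tag{9}$$
This gives $|n|\le C\int|z|\,|dt|=O(1/|\tau|)=o(1/h)$. So the solution exists, and (9) holds, on all of $\Gamma_2$.

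By (8), $u=-V(t-\tau)+o(1/h)$ when $t-\tau=O(h)$, and $u=V(t-2\pi)+o(1/h)$ when $t-2\pi=O(h)$. Now use
$$z(t)=z(\tau)\exp\int_\tau^tu+b\int_\tau^t\Big(\exp\int_{t'}^tu\Big)dt'.$$
At $t=2\pi$ the first term is $O(bh\,e^{2L-k/a})=o(bh)$. Rescaling time by $h$ and applying dominated convergence, justified by (9), we get
$$\int_{\Gamma_2}z\,dt=\ell z(\tau)(1+o(1))+O(bh),\qquad z(2\pi)\sim b\ell. \tag{10}$$

Let $\Delta=\int_{\Gamma_1\cup\Gamma_2}z\,dt$. Since $4b\ell^2e^G=\pi ac\,e^s/\mu\sim e^s/\tau$, the estimates (7), (9) and (10) give
$$\tau\Delta=(1+w)e^s+o(1),\qquad \int_{\Gamma_1\cup\Gamma_2}|t|\,|z|\,|dt|=O(1).$$
We also have $S(2\pi)=O(a^2)$, $S'(2\pi)=1+O(a)$ and $B(2\pi)=-\pi a+O(a^2)$. Substituting in (3) yields $u(2\pi)=\pi ac-\Delta+O(1)$, and
$$\tau u(2\pi)=D+o(1),\qquad v(2\pi)=V+O(1),\qquad D:=\mu-(1+w)e^s. \tag{11}$$

### Step 3: return to the section

Put $t=2\pi+\zeta/(V\tau)$, $U=\tau u$, $W=\tau^2(v-V)/2$ and $Y=z/(b\ell)$. By (5) and (6), system (2) becomes
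$$\frac{dU}{d\zeta}=1+o(1),\qquad \frac{dW}{d\zeta}=-1+o(1),\qquad \frac{dY}{d\zeta}=o(1),$$
uniformly on bounded sets. The initial value is $(D,0,1)+o(1)$.

By Rouché's theorem, $U$ has a simple zero at $\zeta=-D+o(1)$, holomorphic in the data. At that zero, $W=D+o(1)$ and $Y=1+o(1)$. By the last formula in (4), $s$ has changed by $W(1+o(1))$. The new value of $w$ is $o(1)$. This proves the convergence.

### Step 4: real data

Outside the $h$-neighbourhoods of $0,\tau,2\pi$ we have $|u_0|\ge k/h\gg|n|$, so $u\ne0$. Inside them $z=o(V)$, and $\dot u$ is asymptotic to $V,-V,V$ respectively. So the zero found in Step 3 is the first return to $\Sigma$.

Let $t_*$ be the return time. Integrating (2) and using (11),
$$\int_0^{2\pi}u=-2\pi c-(v(2\pi)-V)+a(u(2\pi)+\Delta)=-2\pi c+O(1).$$
Also $\int_{2\pi}^{t_*}u=O(1/L)$. By Liouville's formula, the Jacobian in the coordinates $(v,z)$ is
$$\frac{\dot u(0)}{\dot u(t_*)}\exp\int_0^{t_*}(a+u)\,dt\asymp e^{-2\pi c}.$$
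Passing to $(s,w)$ multiplies it by $1+o(1)$. ∎

## 3. The trapping rectangle and its basin

Let $I=[-100,4]$ and $Q=I\times[-\frac12,\frac12]$, in the coordinates $(s,w)$.

**Lemma 3.** *For small $a$ and $\mu\in[1,4]$, we have $P(Q)\subset\operatorname{int}Q$. Every orbit starting in $Z$ either reaches $Q$ or lies on the one-dimensional stable manifold of the equilibrium near the origin.*

*Proof.* On $Q$, the function $s+\mu-(1+w)e^s$ is at most $3+\log2$. It is concave in $s$ and exceeds $-99.5$ at both ends of $I$. So the first claim follows from Theorem 2.

Put $\zeta=x+i(y+ax/2)/\omega=\rho e^{i\varphi}$. Then $\dot\zeta=(a/2+i\omega)\zeta-(1+ia/(2\omega))z$, so
$$|\dot\rho-a\rho/2|\le2|z|,\qquad |\dot\varphi-\omega|\le2|z|/\rho. \tag{12}$$

*Leaving the centre.* The equilibrium is $(az_e,-z_e,z_e)$, with $z_e\sim b/c$. Its characteristic polynomial is $(\lambda^2-a\lambda+1)(\lambda+c-az_e)+z_e(\lambda-a)$. The eigenvalues are $-c+o(1)$ and $a/2\pm i\omega+o(a)$, so the stable manifold is a curve.

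Let tildes denote coordinates centred at the equilibrium. They also satisfy (12), and $\dot{\tilde z}=z_e\tilde x+(x-c)\tilde z$. While $\tilde\rho\le c/2$, we have
$$\tfrac{d}{dt}|\tilde z|\le-\tfrac c4|\tilde z|\quad\text{if }|\tilde z|\ge\tfrac a8\tilde\rho,\qquad\quad \tfrac a4\tilde\rho\le\dot{\tilde\rho}\le\tfrac{3a}4\tilde\rho\quad\text{if }|\tilde z|\le\tfrac a8\tilde\rho.$$
An orbit from $Z$ that never enters the cone $|\tilde z|\le a\tilde\rho/8$ has $\tilde\rho\le8|\tilde z|/a\le16/a\ll c$, and converges to the equilibrium. Any other nonconstant orbit stays in the cone, once inside, until $\tilde\rho=c/2$. This takes more than one unit of time, during which $-2c\le x-c\le-c/3$. On arrival, therefore, $0<z<4b/c<bh$.

*Spiralling out.* Let
$$H(\rho)=\int_{-\pi}^{\pi}(\rho\cos\varphi-c)_+\,d\varphi=2c(\tan\theta-\theta),\qquad\cos\theta=c/\rho .$$
Then $H'(\rho)=2\sin\theta$. For a large constant $M$, define $\rho_*$ by $H(\rho_*)=\log(c/4\pi b)-M$. From now on $\theta$ is the corresponding angle, so $\theta\sim\tau/2$ with $\tau$ as in (5).

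Suppose $c/4\le\rho\le\rho_*$ and $0<z\le1/a$. Then $\dot\varphi=1+O(\tau)$, and
$$\frac{dz}{d\varphi}\le2b+U(\varphi)z,\qquad U=\big(\rho_*(\cos\varphi)_+-c\big)(1\pm C\tau),$$
where the sign is that of the first factor. We have $|U|\ge k\operatorname{dist}(\varphi,\pm\theta)/h^2$ on the circle. Since $\tau L\to0$, we also have $\int U_+=H(\rho_*)+o(1)$.

Integrate this linear inequality successively over the arcs where $U>0$ and $U<0$, as in Steps 1 and 2. This gives $z\le Cbh$ at each passage through $-\theta$, and in general
$$z\le Cbh\Big(1+e^{H(\rho_*)}e^{-k\operatorname{dist}(\varphi,\theta)^2/h^2}\Big).$$
Thus $z=o(1/a)$. The integral of $z$ over one turn is at most $(Ce^{-M}+o(1))/\tau$, with $C$ independent of $M$. The term $a\rho/2$ in (12) contributes at least $1/(5\tau)$ per turn.

Fix $M$ large. Then each turn increases $\rho$ by at least $1/(10\tau)$, while $\rho$ varies by $O(1/\tau)\ll c$ within a turn. The assumed bounds therefore persist until $\rho$ reaches $\rho_*$.

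*Reaching $Q$.* During the last two turns before that time, $\rho=\rho_*+O(1/\tau)$, so $x-c=\rho_*\cos\varphi-c+o(1/h)$. The orbit therefore crosses $\Sigma$ at an angle $\varphi=-\theta+o(h)$. At this crossing $z\sim b\ell$, exactly as in (10).

The associated function $u_0$ is $\rho e^{at/2}\cos(\varphi+\omega t)-c$, which gives $G=H(\rho)+o(1)$. Hence $-M-C\le s\le0$ and $w=o(1)$. By Theorem 2, while $s<-100$ each return increases $s$ by an amount between $\frac12$ and $5$. So the orbit reaches $Q$. ∎

## 4. One-dimensional preliminaries

In §§4–6 the letters $x,y,z$ no longer denote the Rössler variables. We use the basic theory of unimodal maps with negative Schwarzian derivative [MS, Chapter II].

### 4.1 Regular families

We consider self-maps
$$F(x,y)=\big(f(x)+e_1(x,y),\ e_2(x,y)\big) \tag{13}$$
of a box $J\times[-\frac12,\frac12]$, where $f(J)\subset\operatorname{int}J$. We identify $f$ with the case $e=0$.

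Say that $F$ has **type $n$** if it has cycles $O_0,\dots,O_n$ of periods $1,2,\dots,2^n$ such that:

- every orbit converges to one of them;
- each has a multiplier in $(-1,1)$;
- for $j<n$, the other multiplier of $O_j$ is less than $-1$;
- $O_n$ is asymptotically stable, and its other multiplier lies in $[-1,1)$.

A family is **regular** at a parameter if the map has some type $n$ there, and $O_n$ is either hyperbolic or undergoes a *nondegenerate supercritical doubling*. The latter means that the multiplier passes through $-1$ with negative derivative in the parameter, and that the return map on the centre manifold has negative Schwarzian derivative at the cycle.

On an interval of regular parameters the doublings are isolated. The type increases by one at each of them and is otherwise locally constant.

**Lemma 4.**

*(a) Let $W\subset J$ be open, with $f(\overline W)\subset W$. Suppose every $f$-orbit that avoids $W$ lands on one of finitely many repelling cycles. If $F$ is $C^1$-close to $f$, then every $F$-orbit either converges to the continuation of one of these cycles or eventually stays in $W\times[-\frac12,\frac12]$.*

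*(b) If an analytic family of interval maps is regular on a compact parameter interval, then so is every sufficiently $C^4$-close analytic family (13).*

*(c) If $f$ has positive entropy, then so does every $F$ that is $C^0$-close to $f$.*

*Proof.* (a) Let $X$ be the compact set of points that never enter $W$. Each lands on a repelling cycle, so by compactness $f$ is uniformly expanding on $X$.

The first coordinates of an $F$-orbit form a pseudo-orbit of $f$. If it enters $W$, it stays there. Otherwise it remains close to $X$, because points at a definite distance from $X$ enter $W$ in bounded time. It is then shadowed by an $f$-orbit. That orbit avoids $f(\overline W)$, hence avoids $W$, and so lands on one of the cycles. The $F$-orbit therefore eventually stays near the hyperbolic continuation of this cycle, and converges to it.

(b) The claim is local in the parameter. Apply (a) with $W$ a small trapping neighbourhood of $O_n$. A hyperbolic sink persists and attracts $W$. At a doubling, both nondegeneracy conditions are open. By the centre manifold theorem, every nearby family has a single such doubling. In a neighbourhood independent of the perturbation, all orbits converge to $O_n$ or to the doubled cycle.

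(c) By Misiurewicz's horseshoe theorem, some iterate $f^l$ maps each of two disjoint closed intervals over a neighbourhood of both. Then $F^l$ maps any curve crossing either corresponding vertical strip to a curve crossing both. So all itineraries between the strips occur. ∎

### 4.2 Results quoted from renormalization theory

For an even unimodal map with $f(0)=1$, let $Rf(x)=\lambda^{-1}f^2(\lambda x)$, where $\lambda=f(1)$. Throughout, "renormalizable" refers to period doubling.

Let $\Omega_r$ be the complex $r$-neighbourhood of $[-1,1]$. Let $\mathcal A_r$ be the affine Banach space of bounded even holomorphic functions on $\Omega_r$ with $f(0)=1$.

The following facts are due to Sullivan, McMullen and Lyubich [MS, Chapter VI; Mc; Ly]. The operator $R$ has an analytic fixed point $g$, with quadratic critical point and negative Schwarzian derivative.

**(R1)** If $f$ is real analytic, even and infinitely renormalizable, with quadratic critical point, then $R^nf\to g$ uniformly on a complex neighbourhood of $[-1,1]$.

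**(R2)** For small $r$ there are arbitrarily large $N$ such that $T=R^N$ is an analytic operator near $g$ in $\mathcal A_r$. The spectrum of $DT(g)$ consists of the simple eigenvalue $\Lambda=\delta^N$ and a compact subset of the open unit disc.

**(R3)** The local unstable manifold is an analytic curve $G_t$, with $RG_t=G_{\delta t}$. For small $t<0$ this family is regular, with doubling from period $2^{n-1}$ to $2^n$ at $t=-\delta^{-n}$. For small $t>0$, $G_t$ has positive entropy.

The Banach space formulation (R2) is [FMP, Theorem 2.4]. It passes from one value of $r$ to smaller ones, because high iterates of $R$ restore the larger domain. Statement (R3) follows from Lyubich's theorem that the unstable manifold crosses the real hybrid classes transversally. At a doubling, the hybrid class is locally the hypersurface on which the multiplier equals $-1$.

### 4.3 The Ricker family

The map $f_\mu$ has negative Schwarzian derivative and a single critical point, $0$. In the coordinate $z=e^s$ it becomes
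$$E_\mu(z)=e^\mu ze^{-z}.$$

Write $f_\mu(s)=\mu-1-\eta(s)^2$, where $\eta(s)=\operatorname{sign}(s)\sqrt{e^s-1-s}$ is an analytic diffeomorphism of $\mathbb R$. For $\mu>1$, the coordinate $\eta(s)/\eta(\mu-1)$ makes $f_\mu$ even, with critical value $1$. We define $R^nf_\mu$ using this coordinate.

The only singular values of $ze^{1-z}$ are $0$ and $1$, and this function belongs to the class $\mathcal E$ of Levin, Shen and van Strien. Their theorems on multiplicative families [LSS, §2] give two facts for $\mu>1$:

**(L1)** A multiplier equal to $-1$ has nonzero derivative in $\mu$.

**(L2)** Every real cycle has a continuous continuation, with the same period, to all larger $\mu$.

**Lemma 5.** *There is $\mu_\infty\in(2,3)$ such that the Ricker family is regular on $[1,\mu_\infty)$ and $f_{\mu_\infty}$ is infinitely renormalizable. There is $\mu_*\in(\mu_\infty,3)$ at which $f_{\mu_*}^3(0)$ is the repelling fixed point $\log\mu_*$.*

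*Proof.* By the negative Schwarzian derivative, either the interior fixed point attracts every orbit, or the map is renormalizable, or its second iterate has a horseshoe. Iterating this standard alternative shows that $f_\mu$ has a finite type, is infinitely renormalizable, or has positive entropy. The first and third cases are open in $\mu$.

The fixed point $\log\mu$ has multiplier $1-\mu$, so the type is $0$ on $[1,2]$. Direct evaluation gives $f_2^3(0)>0.9>\log2$ and $f_3^3(0)<0.6<\log3$. Hence $f_3$ has positive entropy, and $f_{\mu_*}^3(0)=\log\mu_*$ for some $\mu_*\in(2,3)$. The map $f_{\mu_*}$ also has positive entropy.

Let $\mu_\infty$ be the least $\mu\ge1$ at which the type is not finite. By openness, $f_{\mu_\infty}$ is infinitely renormalizable.

If a multiplier equals $-1$ at some $\mu<\mu_\infty$, its derivative is nonzero by (L1). The derivative is negative, since otherwise the doubled cycle would disappear as $\mu$ increases, contradicting (L2). ∎

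### 4.4 Pieces

For an even map $f$ with $f(0)=1$, put $\psi_0^f(x)=f(1)x$ and $\psi_1^f=(f|_{x>0})^{-1}\circ\psi_0^f$. If $f$ is infinitely renormalizable, these maps send $[-1,1]$ onto disjoint subintervals. They satisfy $f\circ\psi_1^f=\psi_0^f$ and $f\circ\psi_0^f=\psi_1^f\circ Rf$.

Consequently the $p=2^n$ compositions $\psi_{i_0}^f\circ\psi_{i_1}^{Rf}\circ\cdots\circ\psi_{i_{n-1}}^{R^{n-1}f}$ can be labelled $\chi_1,\dots,\chi_p$ so that $\chi_p$ is linear and
$$f\circ\chi_j=\chi_{j+1}\ \ (j<p),\qquad f\circ\chi_p=\chi_1\circ R^nf,\qquad \chi_1(1)=f(0). \tag{14}$$
We call the $\chi_j$ the *pieces*.

Both $\psi_i^g$ are contractions of $[-1,1]$. Indeed, $|g(1)|<1$, and the image of $\psi_1^g$ lies between $1$ and the repelling fixed point of $g$. At both of these points $|g'|>1$, since $g'(1)=1/g(1)$. By the minimum principle, $|g'|>1$ between them.

Fix thin neighbourhoods $\Omega\Subset\Omega'\Subset\Omega''$, each of the form $\Omega_r$, with $g(\overline\Omega)\subset\Omega'$ and $g(\overline{\Omega'})\subset\Omega''$. Take them so thin that the following hold near $\overline{\Omega''}$:

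- the $\psi_i^g$ are univalent contractions with disjoint images;
- $1-g$ is the square of a univalent function;
- $R^nf_{\mu_\infty}\to g$.

Let $\mathcal A$ be the space corresponding to $\Omega$. Fix a compact interval $I_*\subset\Omega$ containing $[-1,1]$ in its interior, with $g(I_*)\subset(-1,1]$. We use pieces in two situations.

**(I)** $f\in\mathcal A$ is near $f_0=g$, and $n=N$ is large. Put $\Omega_0=\Omega$.

**(II)** $f=f_\mu$ is near $f_0=f_{\mu_\infty}$, and $n=m$ is large. The pieces are carried back to the coordinate $s$. Let $\Omega_0$ be a large disc containing $I$.

In both situations the pieces of $f_0$ are univalent near $\overline{\Omega''}$. The sets $\chi_j(\overline{\Omega''})$ are small, disjoint and contained in $\Omega_0$.

In (I) this follows from contraction, and the derivatives $\chi_j'$ tend to $0$ as $N\to\infty$. In (II), all but a fixed number of the outermost factors are close to the $\psi_i^g$. The inner factors map $\Omega''$ into an arbitrarily thin neighbourhood of $[-1,1]$. There the outer compositions are univalent, with disjoint images.

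For nearby $f$, possibly complex, the pieces are obtained by pulling back $\chi_p$ along the same inverse branches. They depend analytically on $f$ and satisfy (14).

## 5. Transversality

Write $E=E_\mu$, $z_i=E^i(1)$ and $\Pi=\{z_i:i\ge1\}$. A dot denotes $d/d\mu$.

**Lemma 6.** *Let $\mu>1$. Suppose that $1\notin\Pi$ and that the compact set $\overline\Pi\subset(0,\infty)$ is totally disconnected. Then there is no sequence $\alpha_k\in C_c^\infty(\mathbb C\setminus\{0\})$, each holomorphic near $\overline\Pi$, such that*
$$\sum_k\|\bar\partial\alpha_k\|_\infty<\infty\qquad\text{and}\qquad\sum_k\alpha_k(z_i)=\dot z_i\quad\text{for all }i\ge1.$$

*Proof.* Suppose there is such a sequence. The function $\beta(x)=x^{-1}\sum_k\alpha_k(x)$ on $\Pi$ satisfies
$$\beta(z_1)=1,\qquad\beta(E(x))=1+(1-x)\beta(x). \tag{15}$$

*An invariant functional.* Let $\phi_x(z)=1/(z(z-x))$. Let $\mathcal Q\subset L^1(\mathbb C)$ be the space of finite sums $q=\sum_{x\in\Pi}m_x\phi_x$ with $\sum m_x=0$. Define $\mathcal L(q)=\sum m_x\beta(x)$. Since $\beta(z_2)=2-z_1\ne\beta(z_1)$, we have $\mathcal L\ne0$.

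By the Cauchy–Pompeiu formula,
$$\mathcal L(q)=-\frac1\pi\sum_k\int_{\mathbb C}q\,\bar\partial\alpha_k\,dA .$$
So $\mathcal L$ is bounded. Each $\bar\partial\alpha_k$ has compact support in the connected open set $U=\mathbb C\setminus(\overline\Pi\cup\{0\})$. Therefore
$$\|q_n\|_1\le1\ \text{ and }\ q_n\to0\text{ locally uniformly in }U\quad\Longrightarrow\quad\mathcal L(q_n)\to0. \tag{16}$$

The push-forward $E_*q(w)=\sum_{E(z)=w}q(z)/E'(z)^2$ does not increase the $L^1$ norm. We claim that
$$E_*\phi_x=\frac{\phi_{E(x)}-\phi_{z_1}}{1-x}. \tag{17}$$
Fix a non-real $w$, and integrate
$$\frac{w}{(z-x)(1-z)(E(z)-w)}$$
over the boundary of the square $|\operatorname{Re}z|,|\operatorname{Im}z|\le\frac\pi2+2\pi l$. For large integers $l$, $|E-w|$ is bounded below on this boundary, because $\arg E=o(1)$ wherever $|w|/2\le|E|\le2|w|$. So the integrals tend to $0$.

Since $E'(z)=E(z)(1-z)/z$, the residues at the solutions of $E(z)=w$ add up to $w^2E_*\phi_x(w)$. The remaining residues, at $x$ and $1$, are
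$$\frac{w}{(1-x)(E(x)-w)}\qquad\text{and}\qquad\frac{-w}{(1-x)(z_1-w)}.$$
This proves (17). By (15) and (17), $E_*\mathcal Q\subset\mathcal Q$ and $\mathcal L\circ E_*=\mathcal L$.

*Strict contraction.* Choose $q_n\in\mathcal Q$ with $\|q_n\|_1=1$ and $|\mathcal L(q_n)|\to\|\mathcal L\|$. Invariance forces $\|E_*q_n\|_1\to1$. After passing to a subsequence, $q_n$ converges locally uniformly in $U$ to an integrable holomorphic function $q$. By (16), $q\not\equiv0$.

Let $D$ be a closed disc in the open upper half-plane. Let $h_0,h_1,\dots$ be the infinitely many inverse branches of $E$ on $D$. Put $q^{(j)}=(q\circ h_j)(h_j')^2$, and define $q_n^{(j)}$ in the same way. For $j\ge1$,
$$\int_D\Big(|q_n^{(0)}|+|q_n^{(j)}|-|q_n^{(0)}+q_n^{(j)}|\Big)\,dA\le1-\|E_*q_n\|_1\to0 .$$
So the meromorphic function $q^{(j)}/q^{(0)}$ is nonnegative, and is therefore a constant $t_j>0$. Put $t_0=1$. Integrability of $q$ gives $t:=\sum_jt_j<\infty$. On $h_j(D)$ we then have
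$$(E_*q)(E(z))\,E'(z)^2=\frac t{t_j}\,q(z).$$

Both sides are holomorphic on $E^{-1}(U)\subset U$. This set is connected, because its complement is closed and totally disconnected. Hence all the $t_j$ are equal, contradicting $\sum t_j<\infty$. ∎

**Proposition 7.**

*(a) For large $m$, the curve $\mu\mapsto R^mf_\mu\in\mathcal A$ crosses the local stable manifold of $g$ transversally at $\mu_\infty$.*

*(b) Let $p(\mu)$ be the continuation of $f_{\mu_*}(0)$ as a preperiodic point. Then $\frac d{d\mu}\big(f_\mu(0)-p(\mu)\big)\ne0$ at $\mu_*$.*

*Proof.* (a) By (R1), the curve meets the local stable manifold at $\mu_\infty$. Suppose it is tangent there. Then the $\mu$-derivative of $T^kR^mf_\mu$ at $\mu_\infty$ is $O(\theta^k)$ for some $\theta<1$.

Let $\chi_j^{(0)}$ be the pieces (II), followed by the exponential map. For $k\ge1$, let $\chi_j^{(k)}$ be the pieces (I) of $T^{k-1}R^mf_\mu$. Then $\dot\chi_j^{(k)}=O(\theta^k)$ on $\Omega$, while $|(\chi_j^{(k)})'|$ is bounded below.

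For a word $J=(j_0,\dots,j_k)$, put $\chi_J=\chi^{(0)}_{j_0}\circ\cdots\circ\chi^{(k)}_{j_k}$. For fixed $k$, these maps are univalent on $\Omega$ and have disjoint images. The intervals $\chi_J([-1,1])$ cover $\overline\Pi$, and their lengths tend to $0$ as $k\to\infty$.

Fix $\vartheta\in C_c^\infty(\Omega)$ equal to $1$ near $[-1,1]$. Define $\alpha_k$ on each $\chi_J(\Omega)$ by
$$\alpha_k\circ\chi_J=\vartheta\,\chi_J'\;\frac{\dot\chi^{(k)}_{j_k}}{(\chi^{(k)}_{j_k})'},$$
and put $\alpha_k=0$ elsewhere. Then $\alpha_k$ is holomorphic near $\overline\Pi$. The factor $|\chi_J'|$ cancels in $|\bar\partial\alpha_k|$, so $\|\bar\partial\alpha_k\|_\infty=O(\theta^k)$.

By (14), each $z_i$ equals $\chi_J(1)$ for some word $J$, identically for $\mu$ near $\mu_\infty$. The word can be extended by any number of $1$'s, because $\chi_1^{(k)}(1)\equiv1$ for $k\ge1$. The chain rule now gives $\dot z_i=\sum_k\alpha_k(z_i)$, with only finitely many nonzero terms. The critical point is not periodic, so this contradicts Lemma 6.

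(b) If the derivative vanished, then $\dot z_i$ would be the velocity of the continuation of the preperiodic point $z_i$. It would depend only on that point of the finite set $\Pi$. A single function $\alpha_0$, locally constant near $\Pi$, would then contradict Lemma 6. ∎

## 6. The cascade in two dimensions

### 6.1 Renormalization

Let $\mathbb D$ be the unit disc. In situation (I) or (II), consider maps (13) with $e$ bounded and holomorphic on $\Omega_0\times\mathbb D$. Write $\|e\|$ for the supremum norm. Let $\mathcal B$ be the Banach space of bounded holomorphic maps $\Omega\times\mathbb D\to\mathbb C^2$, and let $Q_*=I_*\times[-\frac12,\frac12]$. Real maps act on $Q_*$ in situation (I), and on $I\times[-\frac12,\frac12]$ in situation (II).

**Lemma 8.** *Near $(f_0,0)$ there is an analytic map $(f,e)\mapsto(\tilde f,\tilde e)\in\mathcal A\times\mathcal B$ that preserves reality and sends $(f,0)$ to $(R^nf,0)$. Let $\tilde F$ be the map (13) defined by $(\tilde f,\tilde e)$.*

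*(a) For real $F$ there is an embedding $\Psi$ of $Q_*$ with $F^p\circ\Psi=\Psi\circ\tilde F$. The sets $F^j\Psi(Q_*)$, $0\le j<p$, are disjoint.*

*(b) For real $F$, the cycles of $f_0$ of periods $1,\dots,2^{n-1}$ continue to saddles with a multiplier less than $-1$. Every orbit converges to one of them or enters $\Psi(Q_*)$.*

*(c) In situation (I), $\|\tilde e\|\le\frac12\|e\|$. For real $F$, the maps $F^j\circ\Psi$, $0\le j<p$, are uniform contractions of $Q_*$ into itself.*

*Proof.* In this proof the $\chi_j$ are the pieces of $f_0$, and $\pi_1$ is the first coordinate.

*The change of variables.* Put $y_*=e_2(0,0)$. The derivative of $f_0^{p-1}$ does not vanish on $\chi_1(\overline{\Omega''})$. So for $(X,Y)\in\Omega''\times\mathbb D$ there is a unique $x$ near $\chi_1(X)$ with
$$\pi_1F^{p-1}(x,\ y_*+Y/2)=\chi_p(X).$$
Put $\Psi_0(X,Y)=(x,y_*+Y/2)$. Then $F^{p-1}\Psi_0(X,Y)=(\chi_p(X),\nu(X,Y))$, where $|\nu|\le\|e\|$.

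On $\Omega'\times\mathbb D$ we obtain
$$\Psi_0^{-1}F^p\Psi_0(X,Y)=H\big(X,\nu(X,Y)\big),$$
where
$$H(X,\nu)=\Big(\chi_p^{-1}\pi_1F^p(\chi_p(X),\nu),\ \ 2e_2(\chi_p(X),\nu)-2y_*\Big).$$
The first component $H_1$ is defined for all $|\nu|<1$, and differs by $O(\|e\|)$ from a function of $X$ alone. Put $u(X)=H_1(X,0)$. The Schwarz lemma gives
$$H_1(X,\nu(X,Y))=u(X)+O(\|e\|^2). \tag{18}$$
In situation (I), Cauchy estimates give
$$|H_2(X,\nu(X,Y))|\le C\big(|g(1)|^N+\|e\|\big)\|e\|, \tag{19}$$
with $C$ independent of $N$.

*Restoring evenness.* The function $u$ is close to $g$ and has a critical point $\xi$ near $0$. On compact subsets of $\Omega'$ we can write $u=u(\xi)-q^2$, with $q$ univalent. The involution $\iota=q^{-1}\circ(-q)$ is close to $-\mathrm{id}$ and satisfies $u\circ\iota=u$.

Let $h$ be the constant multiple of $\mathrm{id}-\iota$ for which $h(u(\xi))=1$. It is close to the identity, depends analytically on $u$, and satisfies $h\circ\iota=-h$. Hence $\tilde f=h\circ u\circ h^{-1}$ belongs to $\mathcal A$.

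Put $\Psi=\Psi_0\circ(h^{-1}\times\mathrm{id})$, $\tilde F=\Psi^{-1}F^p\Psi$ and $\tilde e=\tilde F-(\tilde f,0)$. If $e=0$, then $u$ is even and $h$ is linear, so $(\tilde f,\tilde e)=(R^nf,0)$.

*Parts (a) and (c).* On $Q_*$, the map $\Psi$ is $C^1$-close to $(\chi_1(X),Y/2)$. For $0<j<p$, the map $F^j\Psi$ is $C^1$-close to $(\chi_{j+1}(X),0)$. This gives (a) and the contraction in (c). The bound on $\tilde e$ follows from (18) and (19), by first taking $N$ large and then $\|e\|$ small.

*Part (b).* Choose open intervals $[-1,1]\subset J_1\Subset\cdots\Subset J_p\Subset\operatorname{int}I_*$, and put $W=\bigcup_j\chi_j(J_j)$. By (14), $f_0(\overline W)\subset W$.

The map $f_0$ is infinitely renormalizable and has negative Schwarzian derivative. So every orbit avoiding $W$ lands on one of its repelling cycles of periods $1,\dots,2^{n-1}$, and Lemma 4(a) applies.

An $F$-orbit that stays over $W$ visits a point $(\chi_p(X),\nu)$ with $X\in J_p$ and $|\nu|\le\|e\|$. Its next point is $\Psi_0(H(X,\nu))$. This lies in $\Psi(Q_*)$, because $H(X,\nu)$ is close to $[-1,1]\times\{0\}$. ∎

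By (a) and (b), if $\tilde F$ has type $j$ then $F$ has type $n+j$. Regularity and positive entropy also pass from $\tilde F$ to $F$.

Let $\mathcal T$ be the operator of Lemma 8 in situation (I). Its derivative at $(g,0)$ is block triangular. The diagonal blocks are $DT(g)$ and an operator of norm at most $\frac12$. So $(g,0)$ is a hyperbolic fixed point of $\mathcal T$, with the single unstable eigenvalue $\Lambda$ and unstable manifold $(G_t,0)$.

### 6.2 Parameter scaling

Fix a large $m$. Put $\gamma_0(\mu)=(R^mf_\mu,0)$ on a small complex disc about $\mu_\infty$.

**Lemma 9.** *There is $t_0>0$ with the following property. For every holomorphic curve $\gamma$ close to $\gamma_0$ and real for real $\mu$, there are real numbers $\mu_\gamma$ and $\kappa_\gamma\ne0$, continuous in $\gamma$, such that*
$$\mathcal T^k\gamma\big(\mu_\gamma+\kappa_\gamma\Lambda^{-k}t\big)\longrightarrow(G_t,0)\qquad(k\to\infty).$$
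*The convergence is uniform in $\gamma$ and in complex $|t|\le t_0$. All intermediate iterates lie in the neighbourhood where Lemma 8 applies. Also $\mu_{\gamma_0}=\mu_\infty$.*

*Proof.* By the stable manifold theorem there are analytic coordinates $(u,v)$, respecting reality, in which the stable manifold is $\{u=0\}$ and $(G_t,0)$ is the point $(t,0)$. In an adapted norm,
$$\mathcal T(u,v)=\big(\Lambda u(1+\beta(u,v)),\ v'\big),\qquad|\beta|\le C\|v\|<\tfrac12,\qquad\|v'\|\le\theta\|v\|,$$
for some $\theta<1$. We take $m$ so large that $\gamma_0(\mu_\infty)$ lies well inside this chart.

By Proposition 7(a), $u\circ\gamma_0$ has a simple zero at $\mu_\infty$. So $u\circ\gamma$ has a unique nearby zero $\mu_\gamma$, which is real and simple. Define $\kappa_\gamma$ by
$$\kappa_\gamma^{-1}=(u\circ\gamma)'(\mu_\gamma)\prod_{j\ge0}\big(1+\beta(\mathcal T^j\gamma(\mu_\gamma))\big).$$

Let $(u_j,v_j)$ be the orbit of $\gamma(\mu_\gamma+\kappa_\gamma\Lambda^{-k}t)$. While it stays in the chart, $\|v_j\|\le\theta^j\|v_0\|$ and
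$$u_j=\Lambda^ju_0\prod_{i<j}\big(1+\beta(u_i,v_i)\big)=O(\Lambda^{j-k}t_0).$$
For small $t_0$, it therefore stays in the chart up to time $k$.

The $i$-th factor in this product is $1+O(\theta^i)$. For fixed $i$ it tends, uniformly as $k\to\infty$, to the $i$-th factor in the definition of $\kappa_\gamma$. Hence $(u_k,v_k)\to(t,0)$ uniformly. ∎

**Theorem 10.** *There is $\varepsilon>0$ with the following property. Let $F_\mu=(f_\mu+e_1,e_2)$, where $e$ is holomorphic in $(\mu,x,y)\in\mathcal M\times\Omega_0\times\mathbb D$, real for real arguments, and $\|e\|<\varepsilon$. Then there are parameters $1<\mu_1^F<\mu_2^F<\cdots\to\mu_\infty^F<4$ such that:*

*(a) The family has type $0$ at $\mu=1$ and is regular on $[1,\mu_\infty^F)$, with doublings exactly at the $\mu_n^F$.*

*(b) $F_\mu$ has positive entropy for $\mu_\infty^F<\mu\le4$.*

*(c) $\delta^n(\mu_\infty^F-\mu_n^F)$ has a positive finite limit.*

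*(d) At $\mu_\infty^F$, every orbit converges either to a saddle of period $2^n$, of which there is one for each $n$, or to a Cantor set carrying the dyadic adding machine.*

*(e) $\mu_n^F\to\mu_n$ as $\|e\|\to0$, for $1\le n\le\infty$.*

*Proof.* Lemma 8 in situation (II) turns $F_\mu$ into a curve $\gamma$ within $O(\varepsilon)$ of $\gamma_0$. Put $\mu_\infty^F=\mu_\gamma$.

Fix $t_1\in(0,t_0)$, small enough for (R3) and not a power of $\delta$. Apply Lemma 9, Cauchy estimates and Lemma 4. They give $k_0$, *independent of $F$*, such that for all $k\ge k_0$ the family
$$t\longmapsto\mathcal T^k\gamma(\mu_\gamma+\kappa_\gamma\Lambda^{-k}t)$$
is regular on $[-t_1,-t_1/\Lambda]$ and has positive entropy on $[t_1/\Lambda,t_1]$. By Lemma 8, the same holds for $F_\mu$ on the corresponding $\mu$-intervals. As $k$ ranges over $k\ge k_0$, these intervals cover a punctured neighbourhood of $\mu_\infty^F$. Its radius is at least some $d>0$ independent of $F$.

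First take $e=0$. By Lemma 5 the entropy vanishes to the left of $\mu_\infty$, so $\kappa_{\gamma_0}>0$. Hence $f_\mu$ has positive entropy just to the right of $\mu_\infty$. An interval map has positive entropy exactly when it has a cycle whose period is not a power of $2$. By (L2), $f_\mu$ therefore has positive entropy for every $\mu>\mu_\infty$.

For small $\varepsilon$ we have $\kappa_\gamma>0$ and $|\mu_\infty^F-\mu_\infty|<d/4$. Lemma 4 gives regularity on $[1,\mu_\infty-d/2]$ and positive entropy on $[\mu_\infty+d/2,4]$. Together with the punctured neighbourhood, this proves (a) and (b). Each doubling of the Ricker family is transverse and so moves continuously, which gives (e).

The interval $[-t_1,-t_1/\Lambda]$ contains $N$ consecutive doubling parameters $-\delta^{-j}$ of $G_t$. Each is transverse. For these $j$, Lemma 9 gives
$$\mu_\infty^F-\mu^F_{m+kN+j}=\kappa_\gamma\,\delta^{-kN-j}(1+o(1))\qquad(k\to\infty).$$
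This proves (c), with limit $\kappa_\gamma\delta^m$.

At $\mu_\infty^F$, Lemma 8 applies infinitely often. It produces nested cycles of $2^{m+kN}$ disjoint compact boxes. Their diameters tend to $0$ by Lemma 8(c). Their intersection is therefore a Cantor set on which $F$ is the adding machine. Every orbit that does not converge to one of the saddles enters all these cycles of boxes. This proves (d). ∎

## 7. Proof of Theorem 1

The interval $c\in[c_0,8c_0]$ corresponds to $\mu\in[1,4]$. The assertions about $Q$ and $Z$ are Lemma 3. The flow saturation of a null subset of $Q$ is null in $\mathbb R^3$. So statements about the fate of almost every point of $Q$ extend to almost every point of $Z$.

**Parts 1–4 and 6.** Put $(s,w)=(x,\eta y)$ for a constant $\eta>0$. By Theorem 2, $P$ takes the form (13) with $f=f_\mu$ and
$$e=(-\eta y\exp x,\ 0)+o(1)\quad\text{on }\mathcal M\times\Omega_0\times\mathbb D .$$
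Choose $\eta$ small, and then $a$ small. Then $\|e\|<\varepsilon$, and $P(Q)$ lies in the box $x\in I$, $|y|\le\frac12$. So Theorem 10 applies. Put $c_n=c_0(\mu_n^F)^{3/2}$.

Since $P$ is an embedding, the stable manifolds of the saddles have measure zero. This gives parts 1 and 3. Part 2 follows because $\mu\mapsto c$ is a diffeomorphism.

For $c\le c_\infty$, every ergodic invariant measure is carried by a cycle or by the adding machine. The entropy is then zero by the variational principle. With Theorem 10(b), this gives part 4.

The $c_n$ do not depend on $\eta$, and $\eta$ can be taken arbitrarily small. So Theorem 10(e) gives part 6.

**Part 5.** We use the following theorem of Wang and Young. It is [WY1, Theorems 2, 3 and 8], numbered as in the preprint, with the regularity hypotheses in the form given in [WY2].

> Let $P_\mu^{(j)}:Q\to\operatorname{int}Q$ be families of embeddings that converge in $C^3$, jointly in $(s,w,\mu)$, to a map $(\Theta(s,w,\mu),0)$. Put $f_\mu=\Theta(\cdot,0,\mu)$, and assume:
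>
> (i) the ratio of the Jacobians of $P_\mu^{(j)}$ at any two points is bounded independently of $j$ and $\mu$;
>
> (ii) $f_{\mu_*}:I\to\operatorname{int}I$ has negative Schwarzian derivative, only repelling cycles, and a single critical point, which is nondegenerate and nonrecurrent;
>
> (iii) at $\mu_*$, the critical value and its continuation with fixed itinerary have different $\mu$-derivatives;
>
> (iv) $\partial_w\Theta\ne0$ at the critical point.
>
> Then for all large $j$ there is a set of $\mu$ near $\mu_*$, of positive measure, for which $P_\mu^{(j)}$ has a unique SRB measure. Almost every point of $Q$ is generic for it and has a positive upper Lyapunov exponent.

Take any admissible sequence $(a_j,b_j)$ with $a_j\to0$. Theorem 2 and Cauchy estimates give $C^3$ convergence, with $\Theta=s+\mu-(1+w)e^s$.

Condition (i) is the Jacobian estimate in Theorem 2. Condition (ii) holds at the parameter $\mu_*$ of Lemma 5, by Singer's theorem. Condition (iii) is Proposition 7(b). Condition (iv) holds because $\partial_w\Theta=-e^s$.

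The sequence was arbitrary, so the conclusion holds for all sufficiently small $a$, uniformly in $b$. Since $\mu_\infty<\mu_*<4$, the resulting parameters $c$ lie in $(c_\infty,8c_0)$. The return time is continuous and close to $2\pi$, so genericity and positivity of the exponent pass to the flow. ∎
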